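\documentclass[oneside,11pt]{amsbook}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb}
\numberwithin{equation}{chapter}
\numberwithin{section}{chapter}
\newtheorem{thm}{Theorem}[chapter]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{assumption}[thm]{Assumption}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\calA}{\mathcal A}
\newcommand{\calB}{\mathcal B}
\newcommand{\calE}{\mathcal E}
\newcommand{\calF}{\mathcal F}
\newcommand{\calH}{\mathcal H}
\newcommand{\calR}{\mathcal R}
\newcommand{\eps}{\epsilon}
\newcommand{\ket}[1]{\lvert #1\rangle}
\newcommand{\bra}[1]{\langle #1\rvert}
\DeclareMathOperator{\corr}{cor}

\begin{document}
\frontmatter
\begin{center}
{\huge Gapped Ground States without Anyons\\[1ex] Are Invertible}\\[3ex]
Claude. Autonomous unpublished manuscript
\end{center}

\section*{Abstract}

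We study translation invariant gapped ground states of finite range spin systems on $\ZZ^2$ in which the entropy of a rectangle is at most a constant times its perimeter. We prove that such a state has no charged superselection sector if and only if it is invertible, that is, if and only if its tensor product with some other state is obtained from a product state by a quasi-local dynamics. Thus every non-invertible state of this kind supports an anyon. We do not assume Haag duality, the split property, frustration-freeness or the existence of a gapped boundary.

The text has two parts. Chapter 2 contains the preliminaries, and Chapters 3 to 5 contain the results. In Chapter 3 we show that the gap forces separated regions to be nearly independent. In Chapter 4 we show that either two quadrants of the ground state can be joined by a local operation, or a charged sector exists. In Chapter 5 we use these operations to prepare the ground state approximately, and then remove the error by a Newton iteration.

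\mainmatter

\chapter{Introduction}

Gapped ground states in the same phase are related by a quasi-local dynamics \cite{BMNS}. In the plane, a phase is expected to be determined by its anyons together with a chiral invariant, which can be non-zero even when there are no anyons \cite{Kitaev06}. This picture contains two ways of saying that a state lacks topological order. The first is that it has no anyons. The second is that it is \emph{invertible}: it can be cancelled by stacking a second system on top of it. The two have long been expected to agree \cite{Kitaev13,Freed}. Their agreement is the basic case of the conjecture that anyons determine a phase up to an invertible one.

In an infinite spin system, anyons are described by superselection sectors that can be localized in cones \cite{Naaijkens11}. Cha's thesis \cite{Cha}, and the related work with Naaijkens and Nachtergaele \cite{CNN}, showed that the superselection structure is stable under a quasi-local dynamics, assuming Haag duality and an approximate split property. The motivation given there is the search for a complete set of invariants. Ogata \cite{Ogata} constructed the invariant under approximate Haag duality alone. Naaijkens and Ogata \cite{NO} showed that it is trivial in the phase of a product state, and Bachmann, Getz, Naaijkens and Wray \cite{BGNW} showed that it is trivial for invertible states.

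These results all pass from the phase to the anyons. In the other direction one has to construct a dynamics, with uniform locality, from information about representations. The closest result known to us is that of Kim and Ranard \cite{KR}. They map states to string-net states by circuits of finite depth, assuming a gappable boundary (or a doubled state) and the exact entropy identities of the entanglement bootstrap \cite{SKK}. Those identities are not stable under perturbations and are expected to exclude chiral states. Kato and Ogata \cite{KO} relate the identities to sector theory, and Kim, Kitaev and Ranard \cite{KKR} study phases starting from local extendibility conditions. Here we derive the local properties that we need from the spectral gap and an upper bound on the entropy.

Our main result, Theorem \ref{thm:main}, is the following.
\begin{quote}\em
A translation invariant gapped ground state on $\ZZ^2$ that obeys an area law is invertible if and only if it has no anyons.
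\end{quote}
The area law is only the inequality $S(X)\le K|\partial X|$ for rectangles. By a recent theorem \cite{OpenAI}, it is automatic for limits of unique ground states of uniformly gapped finite systems. We do not classify the invertible phases, nor the phases with a given non-trivial anyon theory.

\section{Summary of Main Results}

\subsection{Decay of mutual information}
Consider two regions that approach each other only near a few points, where they leave a gap of width $w$. We show that the ground state on their union is exponentially close in $w$ to a product, however large the regions are (Theorem \ref{thm:decouple}). This takes the place of the split property. The plan of proving a sublinear bound on mutual information and then amplifying it with the gap also underlies \cite{OpenAI}, which treats collars of growing width in finite systems. We obtain the sublinear bound from a Cantor set construction, and we amplify it on one length scale after another.

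\subsection{Construction of charges}
Suppose that we are given the ground state on two opposite quadrants, without their tips. A local operation can always join them, but it may leave opposite charges on the two sides of the joint. We push one side off to infinity and show that the resulting representation satisfies the superselection criterion. If there are no anyons, it follows that the joint is a good one (Theorem \ref{thm:junction}). Along the way we obtain a form of approximate Haag duality from translation invariance. For gapped states that are not translation invariant this duality can fail \cite{WW}.

\subsection{Invertibility}
Placing these joints on a checkerboard gives a circuit that prepares the ground state up to a small local error, in the manner of Brand\~ao and Kastoryano \cite{BK}. We have no control over the range of this circuit. We therefore prove a threshold theorem: if the error is below a universal constant at one sufficiently large scale, then the state is exactly invertible (Theorem \ref{thm:threshold}).

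\part{Preliminaries}

\chapter{Infinite quantum spin systems}

In this chapter we fix the setting and collect the tools that we use. Our general references are \cite{BR,Takesaki}.

Let $\calA$ be the quasi-local algebra on $\ZZ^2$ with a spin of dimension $q\ge2$ at each site, and $\calA_X$ the subalgebra of a set $X$. We write $\|f\|_X$ for the norm of a functional $f$ restricted to $\calA_X$, and $XY$ for the union of disjoint sets. Distances are taken in the maximum norm. The constants $K<\infty$ and $c>0$ may change from line to line.

A polygonal region of the plane stands for the set of sites $z$ such that $z+(\eta,\eta^2)$ lies in its interior for all small $\eta>0$. This convention respects unions, complements and lattice translations. Put $Q_n=[-n,n]^2$. A \emph{cone} has opening angle in $(0,2\pi)$, and its apex is the origin unless we say otherwise. Two cones \emph{cover} if every direction is interior to one of them.

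\section{Dynamics}

A time-dependent interaction $\Phi(X,s)$, $0\le s\le1$, with terms continuous in $s$, has a finite $F$-norm if
\[
\sup_s\,\sup_{x,y}\ \frac1{F(|x-y|)}\sum_{X\ni x,y}\|\Phi(X,s)\|<\infty .
\]
If this holds with $F(r)=(1+r)^{-p}$ for every $p$, we call the automorphism $\alpha$ generated at time one \emph{quasi-local}. Both $\alpha$ and $\alpha^{-1}$ then obey Lieb--Robinson bounds. In particular, for $a\in\calA_X$ and $X\subset Y$, the element $\alpha^{-1}(a)$ is within
\begin{equation}\label{eq:localize}
K\|a\|\sum_{x\in X}\sum_{y\notin Y}F(|x-y|)
\end{equation}
of an element of $\calA_Y$ \cite{NSY}.

\begin{defn}[cf.\ \cite{Kitaev13,KSY}]
A pure state $\omega$ on $\calA$ is \emph{invertible} if there are a second spin system $\calB$ on $\ZZ^2$, with spins of one finite dimension, and a pure state $\nu$ on $\calB$ such that $\omega\otimes\nu=\phi\circ\alpha$. Here $\phi$ is a pure product state over the sites and $\alpha$ is a quasi-local automorphism of $\calA\otimes\calB$.
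\end{defn}

A \emph{channel} supported in a finite set $X$ is a unital completely positive map $\calE$ of $\calA_X$, extended to $\calA$ by the identity. It \emph{resets} $C\subset X$ if $\calE(\calA)\subset\calA_{C^c}$, so that the output does not depend on the input on $C$. A \emph{circuit of range $\ell$} is a finite product of layers of unitary gates. The gates of a layer have disjoint supports, and the maximal gate diameters of the layers add up to at most $\ell$.

\section{Ground states}

The following assumption is in force from Section \ref{sec:sectors} on.

\begin{assumption}\label{ass:main}
The state $\omega$ is a pure, translation invariant ground state of a translation invariant finite range interaction. In its GNS representation $(\pi_0,\calH_0,\Omega)$, the Hamiltonian satisfies $H\Omega=0$ and $H\ge\gamma(1-\ket\Omega\bra\Omega)$ with $\gamma>0$. The entropy of an $a\times b$ rectangle is at most $K(a+b)$.
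\end{assumption}

Let $\tau_t$ be the dynamics. For $a\in\calA_X$ and $b\in\calA_Y$ with $X$ finite, we have the Lieb--Robinson bound and exponential clustering \cite{HK,NS}:
\begin{align}
\|[\tau_t(a),b]\|&\le K\|a\|\|b\|\,e^{v|t|}\sum_{x\in X,\,y\in Y}e^{-|x-y|},\label{eq:LR}\\
|\omega(ab)-\omega(a)\omega(b)|&\le K\|a\|\|b\|\,|X|\,e^{-\mu d(X,Y)}.\label{eq:cluster}
\end{align}

The next proposition explains the scope of the assumption. Nothing else depends on it.

\begin{prop}
Consider a translation invariant finite range interaction on a sequence of growing centered squares, with periodic boundary conditions or with uniformly bounded finite range boundary terms. Suppose the ground states are unique and uniformly gapped. Then every translation invariant weak$^*$ limit point satisfies Assumption \ref{ass:main}.
\end{prop}

\begin{proof}
The inequality $\omega(a^*[H,a])\ge\gamma(\omega(a^*a)-|\omega(a)|^2)$ for local $a$ passes to the limit. It gives the gap, and also purity, because $\pi_0(\calA)'$ commutes with $H$.

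Theorem 1.1 of \cite{OpenAI} states that the unique ground state of a finite range Hamiltonian on a finite induced subgraph of $\ZZ^2$ satisfies $S(X)\le K|\partial X|$. The constant depends only on the spin dimension, range, interaction strength and gap. This covers boundary terms. In the periodic case, fold the torus along both axes, adding decoupled spins in a field where fewer than four sites meet. A rectangle $X$ in the middle of the folded square corresponds to four distant rectangles. By clustering and translation invariance, their joint entropy tends to $4S(X)$.
\end{proof}

\section{Superselection sectors}\label{sec:sectors}

\begin{defn}[\cite{Naaijkens11,Cha}]
A representation $\pi$ satisfies the \emph{superselection criterion} if, for every cone $\Lambda$ with any apex, the restrictions of $\pi$ and $\pi_0$ to $\calA_{\Lambda^c}$ are unitarily equivalent. The state $\omega$ \emph{has no anyons} if every irreducible representation satisfying the criterion is equivalent to $\pi_0$.
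\end{defn}

Put $\calR(Z)=\pi_0(\calA_Z)''$. This is a factor because $\pi_0$ is irreducible. A state $\psi$ on $\calA$ is \emph{normal on $Z$} if its restriction to $\calA_Z$ extends to a normal state of $\calR(Z)$. It is \emph{normal} if this holds for $Z=\ZZ^2$.

\begin{lemma}\label{lem:normal}
Let $\psi$ be a state on $\calA$.
\begin{enumerate}
\item For each $Z$ there is a central projection $z_Z\in\calA^{**}$, independent of $\psi$, such that $\psi$ is normal on $Z$ if and only if $\psi(z_Z)=1$. It is unaffected by finite changes of $Z$, and $1-\psi(z_Z)\le\|\psi-\omega\|_Z$.
\item The state $\psi$ is normal on $Z$ if and only if $\|\psi-\omega\|_{Z\setminus Q_n}\to0$.
\item If $\psi$ is normal on every cone, its GNS representation satisfies the superselection criterion.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $z_Z\in\calA_Z^{**}$ be the central support of $\pi_0|_{\calA_Z}$. It commutes with $\calA_Z$ and with $\calA_{Z^c}$, and it does not change when $\calA_Z$ is tensored with a matrix algebra. Since $\omega(z_Z)=1$, this proves (1) and the ``if'' part of (2). Conversely, a normal state of $\calR(Z)$ extends to a normal state of $B(\calH_0)$. Any two such states approach each other in norm on $\calR(Q_n^c)$, because these algebras decrease to the scalars. So far we have used only that $\omega$ is pure.

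For (3), first note that $\calR(\Lambda)$ is infinite for each cone, as in \cite{Naaijkens11}. Otherwise the tracial state would be normal on $\Lambda$. By (2) and translation invariance $\omega$ would be tracial, contradicting purity. Up to a finite set, a cone with any apex lies in a cone with apex $0$. So the GNS representation $\pi$ of $\psi$ is quasi-equivalent to $\pi_0$ on both $\calA_\Lambda$ and $\calA_{\Lambda^c}$. The commutants of $\pi(\calA_{\Lambda^c})$ and $\pi_0(\calA_{\Lambda^c})$ contain copies of $\calR(\Lambda)$ and hence are properly infinite. On separable spaces, quasi-equivalent representations with properly infinite commutants are unitarily equivalent \cite[Section V.3]{Takesaki}.
\end{proof}

\section{Entropy and recovery}

If $X$ is finite, then $\calH_0=\calH_X\otimes\calH_{X^c}$. Hence $\omega$ has a density matrix $\rho_X$ of finite rank on every finite or cofinite set, and $S(X)=S(X^c)$. Entropies refer to $\omega$ and to such sets. We use the conditional entropy $S(C|B)$, the mutual informations $I(A:C)$ and $I(A:C|B)$, and
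\[
\corr(X,Y)=\|\rho_{XY}-\rho_X\otimes\rho_Y\|_1 .
\]
Let $\mathsf F(\rho,\sigma)=\|\sqrt\rho\sqrt\sigma\|_1$ and $\beta=(2-2\mathsf F)^{1/2}$. Besides strong subadditivity and the chain rule, we need three facts.

\begin{enumerate}
\item[(E1)] The distance $\beta(\rho,\sigma)$ is the least distance between purifications \cite{Uhlmann}. Also $\beta^2\le\|\rho-\sigma\|_1\le2\beta$ and $\mathsf F(\rho_{XY},\rho_X\otimes\rho_Y)^2\ge e^{-I(X:Y)}$.
\item[(E2)] If two states differ by $\eta$ in trace norm, their conditional entropies $S(C|B)$ differ by at most $K\sqrt\eta\,(1+\log\dim\calH_C)$ \cite{Winter}.
\item[(E3)] There is a quantum operation from $B$ to $BC$ that maps $\rho_{AB}$ to a state whose fidelity $\mathsf F$ with $\rho_{ABC}$ is at least $e^{-I(A:C|B)/2}$ \cite{FR}.
\end{enumerate}

Following \cite{SKK}, for disjoint finite sets we put
\[
\Delta(C;B,D)=S(C|B)+S(C|D)=I\big(C:(BCD)^c\,\big|\,B\big)\ge0 .
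\]
This is symmetric and decreasing in $B$ and $D$. For infinite $B$ and $D$ we define it as the infimum over finite subsets. It satisfies
\begin{equation}\label{eq:chain}
\Delta(C_1C_2;B,D)=\Delta(C_1;B,DC_2)+\Delta(C_2;BC_1,D).
\end{equation}
If $X\supset B$, and $X$, $Y$ and $CD$ are disjoint, then
\begin{equation}\label{eq:cmi}
I(C:Y|X)\le\Delta(C;B,D).
\end{equation}

\begin{lemma}\label{lem:recover}
Let $B,C,D$ be finite with $\Delta(C;B,D)\le\eps$. There is a channel $\calE$ supported in $BC$ that resets $C$, such that $\|\psi\circ\calE-\psi\|_{D^c}\le6\sqrt\eps$ for every state $\psi$ with $\|\psi-\omega\|_{BCD}\le\eps$.
\end{lemma}

\begin{proof}
For $\psi=\omega$ this is (E3) with $A=(BCD)^c$, and the error is at most $2\sqrt\eps$. For general $\psi$, purify its restriction to a finite set containing $BCD$. By (E1) the purification is within $\sqrt\eps$ of the image of $\Omega$ under an isometry on $A$. This isometry commutes with the channel.
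\end{proof}

\begin{lemma}\label{lem:test}
Let $X$ be finite, $Y\subset X^c$ cofinite, and $\eta=\corr(X,Y)$.
\begin{enumerate}
\item There is a channel $\calE$ supported in $Y^c$ that resets $X$ and has $\|\omega\circ\calE-\omega\|\le4\sqrt\eta$.
\item There is a \emph{test} $0\le\Pi\le1$ in $\calA_{Y^c}$ with $\omega(1-\Pi)\le\eta$, such that for every state $\psi$ of $Y^c$ and a finite auxiliary system $E$,
\[
\beta(\psi_{XE},\rho_X\otimes\psi_E)\le3\,\psi(1-\Pi)^{1/2}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $M=(XY)^c$. By (E1) there is an isometry $V:\calH_M\to\calH_{M_1}\otimes\calH_{M_2}$ such that $V\Omega$ is within $\sqrt\eta$ of $\xi\otimes\zeta$. Here $\xi$ purifies $\rho_X$ on $XM_1$, and $\zeta$ purifies $\rho_Y$ on $M_2Y$. For (1), apply $V$, replace the state of $XM_1$ by $\xi$, and apply an operation that inverts $V$ on its range.

For (2), let $\Pi=V^*(\ket\xi\bra\xi\otimes1)V$. The isometry $V$ maps a purification of $\psi$ to within $(2\psi(1-\Pi))^{1/2}$ of a unit vector $\xi\otimes\chi$. This number bounds both $\beta(\psi_{XE},\rho_X\otimes\chi_E)$ and $\beta(\chi_E,\psi_E)$.
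\end{proof}

\part{Results}

\chapter{Decay of mutual information}

In this chapter we show that separated regions are nearly independent. We first determine the entropy to leading order. We then use the gap to turn errors that are small compared with a length into errors that are exponentially small. Nothing is assumed here about anyons.

\section{Segments and squares}

\begin{lemma}\label{lem:segment}
For every integer $b\ge1$ and every $\eps>0$ there are $m$ and $K$ such that $I(Z:Y)\le\eps n+K$ whenever $Z$ is an $n\times b$ or $b\times n$ rectangle and $d(Z,Y)\ge m$.
\end{lemma}

\begin{proof}
Call such a rectangle a segment of length $n$. For a segment $G$ of length $g$, expanding in matrix units and using \eqref{eq:cluster} gives
\[
\corr(G,Y)\le Kq^{2bg}\,bg\,e^{-\mu d(G,Y)} .
\]
By (E2) there is an integer $\lambda\ge1$ such that $I(G:Y)\le1$ whenever $d(G,Y)\ge\lambda g$.

Let $m=(2\lambda+1)^j$. Cut $Z$ into segments of length $m$ and a shorter remainder. From each segment remove the middle part of relative length $1/(2\lambda+1)$. Repeat this in the remaining parts, for $j$ rounds in all. List the removed segments $G_1,G_2,\dots$ by decreasing length. The distance from $G_i$ to $YG_1\cdots G_{i-1}$ is at least $\lambda$ times its length, so
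\[
I(G_i:Y|G_1\cdots G_{i-1})\le I(G_i:YG_1\cdots G_{i-1})\le1 .
\]
Every site that was not removed contributes at most $2\log q$ in the chain rule. Therefore
\[
I(Z:Y)\le n\Big(\frac2{2\lambda+1}\Big)^j+2b\log q\,\Big[n\Big(\frac{2\lambda}{2\lambda+1}\Big)^j+m\Big],
\]
and it suffices to take $j$ large.
\end{proof}

The next proof uses a bound on the width of the entanglement spectrum. For bounds of this kind see \cite{AHS} and \cite[Section 3]{OpenAI}.

\begin{lemma}\label{lem:square}
There are an integer $\lambda$ and a constant $K$ such that $I(Q:Y)\le K$ whenever $Q$ is a square of side $r$ and $d(Q,Y)\ge\lambda r$.
\end{lemma}

\begin{proof}
We may assume that $r$ is large. Let $p_i>0$ be the eigenvalues of $\rho_Q$, and let $k=-\log\rho_Q$ on the support and $k=0$ on the kernel. The gap gives
\[
\gamma\operatorname{Var}(k)\le\tfrac12\,\omega([k,[H,k]]).
\]
Interaction terms inside $Q$ do not contribute, since $k$ commutes with $\rho_Q$. The terms that cross the boundary are a sum of $O(r)$ products $a\otimes b$ of bounded norm. In the Schmidt bases, each contributes at most
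\[
\sum_{i,j}\sqrt{p_ip_j}\,\log^2(p_i/p_j)\,|a_{ij}b_{ij}|\le3\sum_{i,j}(p_i+p_j)|a_{ij}b_{ij}|\le6\|a\|\|b\| .
\]
Hence $\operatorname{Var}(k)\le Kr$.

Let $P$ project onto the eigenvectors with $-\log p_i\le S(Q)+r$. Its rank is at most $e^{Kr}$ by the area law, and $\eta=\omega(1-P)\le K/r$. Measuring $P$ leaves $\rho_Q$ and $\rho_Y$ unchanged and raises $S(QY)$ by at most $\log2$. Conditioning on the outcome gives
\[
I(Q:Y)\le2\log2+I_P+\eta I_{1-P},
\]
where $I_P$ and $I_{1-P}$ are the mutual informations in the conditional states. The last term is at most
\[
2\omega(k(1-P))\le2\eta S(Q)+2\sqrt{\eta\operatorname{Var}(k)}\le K .
\]
Expanding in matrix units on the range of $P$, we see from \eqref{eq:cluster} that the other conditional state is within $e^{Kr-\mu\lambda r}$ of a product. So $I_P\le1$ for large $\lambda$, by (E2).
\end{proof}

\section{The leading term of the entropy}

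Let $s_h(b)=\lim_{a\to\infty}S(a\times b)/a$ be the entropy per unit length of a horizontal strip of width $b$. The limit exists by subadditivity. It is concave in $b$ by strong subadditivity, non-negative, and bounded by the area law. Hence it increases to a limit $2\sigma_h$. Define $s_v$ and $\sigma_v$ in the same way for vertical strips. Tile the plane by squares of side $r$, called \emph{cells}. For a side $e$ of a cell, let $s_e$ and $\sigma_e$ be the quantities for its direction.

\begin{prop}\label{prop:leading}
Fix $N$. Uniformly over unions $X$ of at most $N$ cells,
\begin{equation}\label{eq:leading}
S(X)=r\sum_{e\subset\partial X}\sigma_e+o(r).
\end{equation}
Consequently $\Delta(C;B,D)=o(r)$ for disjoint unions $B,C,D$ of at most $N$ cells, provided that every cell adjacent to $C$ lies in $BCD$.
\end{prop}

\begin{proof}
We first show that there is a sequence $\eta_r\to0$ such that
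\begin{equation}\label{eq:lower}
I(A:C|B)\ge r\sum_{e\text{ between }A\text{ and }C}(2\sigma_e-\eta_r)
\end{equation}
for all disjoint unions of cells, regardless of the number of cells. Fix $b$ and $\eps$, and take $m$ from Lemma \ref{lem:segment}. Along the middle of each side $e$ in the sum, place adjacent segments $A_e\subset A$ and $C_e\subset C$ of width $b$ and length $r-2(m+b)$. They have distance at least $m$ from $B$ and from the segments of other sides. Let $A'=\bigcup A_e$ and $C'=\bigcup C_e$. By the chain rule and Lemma \ref{lem:segment},
\begin{align*}
I(A:C|B)&\ge S(A'|B)+S(C'|B)-S(A'C'|B)\\
&\ge\sum_e\big(S(A_e)+S(C_e)-S(A_eC_e)-2\eps r-K\big).
\end{align*}
Each summand, divided by $r$, tends to $2s_e(b)-s_e(2b)-2\eps$. Letting $b\to\infty$ and $\eps\to0$ proves \eqref{eq:lower}. The case $A=X$, $C=X^c$, $B=\emptyset$ is the lower bound in \eqref{eq:leading}.

Next we prove the upper bound for one cell $Q$. Take $\lambda$ from Lemma \ref{lem:square}, and a square array with $n(\lambda+1)$ cells on a side. Let $U$ consist of every $(\lambda+1)$-th row, and $V$ of every $(\lambda+1)$-th column. Subadditivity gives
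\[
\limsup_{n\to\infty}n^{-2}\big(S(U)+S(V)\big)\le2(\lambda+1)(\sigma_h+\sigma_v)r .
\]
The boundary of $U\cup V$ has $2\lambda n^2+O(n)$ sides of each direction. So \eqref{eq:lower} gives
\[
\liminf_{n\to\infty}n^{-2}S(U\cup V)\ge2\lambda(\sigma_h+\sigma_v-\eta_r)r .
\]
By Lemma \ref{lem:square}, $S(U\cap V)\ge n^2(S(Q)-K)$. Strong subadditivity for $U$ and $V$ now yields $S(Q)\le2(\sigma_h+\sigma_v)r+o(r)$.

For general $X$, add one cell at a time and apply \eqref{eq:lower} in $S(XQ)=S(X)+S(Q)-I(X:Q)$. Finally, the boundary terms cancel in
\[
\Delta(C;B,D)=S(BC)-S(B)+S(CD)-S(D),
\]
since $C$ shares no side with $(BCD)^c$.
\end{proof}

\section{Amplification}

We apply the Gaussian filter of \cite{Hastings} to a partial swap of two copies of the system.

\begin{lemma}\label{lem:amplify}
There are $K$ and $\kappa>0$ with the following property. Let $X\subset X'$ and $Y\subset Y'$, where $X'$ is finite, $Y'$ is cofinite, and $d(X',Y')$ exceeds the range of the interaction. Put $M=(X'Y')^c$ and $\Theta=\sum_{z\in M,\,y\in XY}e^{-|z-y|}$. Then
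\[
\corr(X,Y)\le Ke^{2I(X':Y')}\,\Theta^\kappa .
\]
\end{lemma}

\begin{proof}
We may assume $0<\Theta<1$. The doubled system has the ground state $\Psi=\Omega\otimes\Omega$ and the gap $\gamma$. We write $H$ and $\tau_t$ for its Hamiltonian and dynamics.

By (E1) there is an isometry $V:\calH_M\to\calH_{M_1}\otimes\calH_{M_2}$ such that $V\Omega$ has squared overlap at least $e^{-I(X':Y')}$ with a product vector for the cut $X'M_1|M_2Y'$. Let $T$ swap the two copies of $X'$, and let $T_1$ swap those of $M_1$. Put
\[
W=Tu,\qquad u=(V\otimes V)^*T_1(V\otimes V).
\]
Then $u$ is supported in $M$, and $W$ is a self-adjoint contraction. The number $p=\langle\Psi,W\Psi\rangle$ is the trace of the square of the marginal of $V\Omega$ on $X'M_1$. Hence $p\ge e^{-2I(X':Y')}$.

Let $a$ be a local operator of norm one on $XY$ in the first copy. The expectations of $a$ and $TaT$ in $\Psi$ are those of $a$ in $\rho_{XY}$ and in $\rho_X\otimes\rho_Y$. The unitary $G_t=T\tau_t(T)$ solves
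\[
\partial_tG_t=iG_t\,\tau_t(THT-H).
\]
Only terms that meet both $X'$ and its complement contribute to $THT-H$, and all of them meet $M$. So \eqref{eq:LR} bounds both $\|[G_t,a]\|$ and $\|[\tau_t(u),a]\|$ by $Ke^{v|t|}\Theta$. Therefore
\[
\|\tau_t(W)\,a-TaT\,\tau_t(W)\|=\|[G_t\tau_t(u),a]\|\le Ke^{v|t|}\Theta .
\]
Average over $t$ with a centered Gaussian of variance $s$. The average $\widetilde W$ of $\tau_t(W)$ is self-adjoint, and $\widetilde W\Psi=e^{-sH^2/2}W\Psi$ is within $e^{-s\gamma^2/2}$ of $p\Psi$. Taking expectations in $\Psi$ gives
\[
p\,\corr(X,Y)\le2e^{-s\gamma^2/2}+Ke^{sv^2/2}\Theta .
\]
Choose $s$ with $e^{-s(\gamma^2+v^2)/2}=\Theta$.
\end{proof}

\begin{thm}\label{thm:decouple}
For every $\delta\in(0,1]$ and every integer $k\ge1$ there are $K$ and $c>0$ with the following property. Let $P$ be a non-empty set of at most $k$ points in the plane, let $w\ge1$, and let $X$ be finite. If
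\[
|x-y|\ge\max\{w,\ \delta\,d(x,P)\}\qquad\text{for all }x\in X,\ y\in Y,
\]
then $\corr(X,Y)\le Ke^{-cw}$ and $I(X:Y)\le K$.
\end{thm}

\begin{proof}
We start with a wide gap near $P$ and halve its width repeatedly. Enlarge $Y$ to the cofinite set of all sites allowed by the hypothesis. Put
\[
u(z)=\tfrac12\big(d(z,X)-d(z,Y)\big),\qquad t(z)=\tfrac{\delta}{16}\,d(z,P).
\]
Both functions are $1$-Lipschitz. The hypothesis implies $|x-y|\ge\delta d(y,P)/2$, so $|u|\ge\max\{w/2,4t\}$ on $XY$. For a positive function $g$, let $X[g]=\{u\le-g\}$ and $Y[g]=\{u\ge g\}$. For large powers $r$ of two, define
\[
g_r=\max\{r,\,t-r\}+t/r,\qquad g_r'=\max\{r/4,\,t-3r/4\}+t/r .
\]
These functions are $1$-Lipschitz, the sets $X[\cdot]$ are finite, and the sets $Y[\cdot]$ are cofinite. Moreover,
\begin{equation}\label{eq:profiles}
g_r'=g_r+r/4\ \text{ on }\{t\ge2r\},\qquad g_{r/2}=g_r'+r/4+t/r\ \text{ everywhere}.
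\end{equation}
Put $I_r=I(X[g_r]:Y[g_r])$. We claim that there is an $r_0$, independent of $X,Y,P$ and $w$, such that for $r\ge r_0$
\begin{equation}\label{eq:step}
I_r\le1\quad\Longrightarrow\quad\corr(X[g_{r/2}],Y[g_{r/2}])\le e^{-cr}\ \text{ and }\ I_{r/2}\le I_r+e^{-cr}.
\end{equation}

First we pass from $g_r$ to $g_r'$, using cells of side $r/16$. Let $C$ be the union of the cells that meet $X[g_r']\cap\{t\le3r\}$. Among the other cells adjacent to $C$, let $B$ consist of those that meet $X[g_r']$, and $D$ of the rest. The number of these cells is bounded in terms of $\delta$ and $k$, and $u<0$ on all of them. By \eqref{eq:profiles} and the Lipschitz bounds, the set $X_0=X[g_r]\setminus CD$ contains $B$, and $X[g_r']\subset X_0C$. For $Y'\subset\{u>0\}$, inequality \eqref{eq:cmi} and Proposition \ref{prop:leading} give
\[
I(X[g_r']:Y')\le I(X_0:Y')+\Delta(C;B,D)\le I(X[g_r]:Y')+o(r).
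\]
The same argument applies with $-u$ in place of $u$. Hence $I(X[g_r']:Y[g_r'])\le1+o(r)$.

Next apply Lemma \ref{lem:amplify} to $X[g_{r/2}]\subset X[g_r']$ and $Y[g_{r/2}]\subset Y[g_r']$. By \eqref{eq:profiles}, each pair in the sum $\Theta$ has $|z-y|\ge r/8+t(y)/(2r)$. So
\[
\Theta\le Ke^{-r/16}\sum_ye^{-t(y)/(4r)}\le Kr^2e^{-r/16},
\]
which gives the first conclusion in \eqref{eq:step}.

For the second, write $X[g_{r/2}]=X_1X_2$ and $Y[g_{r/2}]=Y_1Y_2$, where $X_2$ and $Y_2$ are the parts in $\{t\le2r\}$. They have $O(r^2)$ sites, while $X_1\subset X[g_r]$ and $Y_1\subset Y[g_r]$. Now
\[
I_{r/2}=I(X_1:Y_1)+I(Y_2:X_1|Y_1)+I(X_2:Y_1Y_2|X_1).
\]
The first term is at most $I_r$. The other two are differences of conditional entropies of $Y_2$ or of $X_2$, and they vanish in $\rho_{X_1X_2}\otimes\rho_{Y_1Y_2}$. By (E2) they are at most $Kr^2e^{-cr/2}$. This proves \eqref{eq:step}, with a smaller $c$.

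For very large $r$ the set $X[g_r]$ is empty and $I_r=0$. If $r_0$ is large enough, \eqref{eq:step} can therefore be iterated down to $r_0$. For $r\le w/4$ we have $g_r\le r+2t\le|u|$ on $XY$, so that $X\subset X[g_r]$ and $Y\subset Y[g_r]$. This proves the theorem for $w\ge8r_0$. For smaller $w$ the first assertion is trivial. The second follows by removing from $X$ the boundedly many sites with $\delta d(x,P)<8r_0$.
\end{proof}

\begin{cor}\label{cor:polygon}
Let $B,C,D$ be bounded polygonal regions with disjoint interiors, such that $C$ shares no boundary segment with $(BCD)^c$. Then $\Delta(nC;nB,nD)$ is bounded as $n\to\infty$.
\end{cor}

\begin{proof}
The boundaries of the three regions form a finite graph with straight edges and vertex set $P$. On the two sides of each edge $e$, erect isosceles triangles $e^+$ and $e^-$ with base $e$. Make them so thin that the rhombi $e^+e^-$ meet only in $P$.

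If two closed polygonal sets meet only in $P$, and the first is bounded, then their points satisfy $|x-y|\ge\delta d(x,P)$ for some $\delta>0$. This condition is invariant under dilation. By Theorem \ref{thm:decouple}, the dilated sets have bounded mutual information. In the rest of the proof all sets are dilated by $n$.

Let $X$ be one of $BC$, $B$, $CD$, $D$. Form $X^-$ by removing the triangles inside its boundary edges, and $X^+$ by adding those outside. For each pair $E\subset E'$ among $X^-\subset X\subset X^+$,
\[
S(E)+S(E')-S(E'\setminus E)=I(E:E'^c)=O(1).
\]
Add the two relations that involve $X$ and subtract the third. Since each rhombus has bounded mutual information with the union of the others, we get
\[
2S(X)=S(X\setminus X^-)+S(X^+\setminus X)-S(X^+\setminus X^-)+O(1)=\sum_{e\subset\partial X}I(e^+:e^-)+O(1).
\]
The edge terms cancel in $\Delta$.
\end{proof}

\chapter{Construction of charges}

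In this chapter we connect the superselection criterion with operations on finitely many spins. We first derive two Markov properties of cones from Corollary \ref{cor:polygon}. We use them to recognize charged sectors, and then to join two quadrants.

\section{Markov properties of cones}

\begin{lemma}\label{lem:core}
Let the cones $\Lambda_1,\Lambda_2$ cover. For every $m$ and $\eps>0$ there are disjoint finite sets $B\subset\Lambda_1\setminus Q_m$ and $D\subset\Lambda_2\setminus Q_m$ with $\Delta(Q_m;B,D)\le\eps$.
\end{lemma}

\begin{proof}
Choose a cone $\Lambda$, not a half-plane, with $\Lambda\subset\Lambda_1$ and $\Lambda^c\subset\Lambda_2$, leaving positive angles to spare on both sides. By symmetry we may assume that $\Lambda$ is convex. Take a lattice vector $x$ in its interior, so long that
\[
\Lambda\cup Q_m\subset(\Lambda\setminus Q_m)-x .
\]
Fix a large integer $L$. Put $W=Q_{2Ln}$ and $E_0=\Lambda\cap W$. For $1\le j<n$ let
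\[
E_j^-=E_0\cup\big(((\Lambda\setminus Q_m)-jx)\cap Q_{Ln}\big),\qquad E_j^+=E_j^-\cup(Q_m-jx),
\]
and let $E_n=E_0\cup((\Lambda-nx)\cap Q_{Ln})$. Then $E_0\subset E_1^-\subset E_1^+\subset E_2^-\subset\dots\subset E_n$.

Let $h(E)=S(E)-S(W\setminus E)$. For $E\subset E'\subset W$ we have
\[
h(E')-h(E)=\Delta(E'\setminus E;E,W\setminus E')\ge0 .
\]
By Corollary \ref{cor:polygon}, $h(E_n)-h(E_0)$ is bounded in $n$. So for large $n$ there is a $j$ with $h(E_j^+)-h(E_j^-)\le\eps$. Put $B=E_j^-+jx$ and $D=(W\setminus E_j^+)+jx$. Then $\Delta(Q_m;B,D)\le\eps$ by translation invariance, and $B\subset\Lambda$. A point of $D\cap\Lambda$ is within $n|x|$ of a point of $\Lambda^c\setminus Q_{Ln}$. Hence $D\subset\Lambda_2$ if $L$ was chosen large enough.
\end{proof}

Liu and van Luijk \cite{LvL} characterized Haag duality by the vanishing of this conditional mutual information for a fixed bipartition. Our sets $B$ and $D$ vary inside the overlap of the cones. This leads to the following form of approximate Haag duality; compare \cite[Proposition 1.2]{Liu}.

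\begin{cor}\label{cor:duality}
Let $\Lambda_1,\Lambda_2$ cover, and let $\psi_1,\psi_2$ be normal states. For every $w$,
\[
\lim_{R\to\infty}\|\psi_1-\psi_2\|_{\Lambda_2^c\cup Q_w\cup Q_R^c}\le\|\psi_1-\psi_2\|_{\Lambda_1\cup Q_w}.
\]
\end{cor}

\begin{proof}
By norm density we may assume that $\psi_i=\sum_j\omega(a_{ij}^*\,\cdot\,a_{ij})$, with finitely many $a_{ij}$ supported in $C=Q_m$ and $m\ge w$. Take $B,D$ from Lemma \ref{lem:core}, and let $A=(BCD)^c$. By (E3), an operation from $B$ to $AB$ recovers $\rho_{ABC}$ from $\rho_{BC}$ up to $2\sqrt\eps$. It commutes with the $a_{ij}$. So it also recovers both $\psi_i$, with an error that tends to zero with $\eps$.

Trace out the sites of $C$ outside $\Lambda_1\cup Q_w$. The input then lies in $\Lambda_1\cup Q_w$, and the output includes $\Lambda_2^c\cup Q_w\cup Q_R^c$ for large $R$. Since the operation contracts the trace norm, the claim follows.
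\end{proof}

\begin{lemma}\label{lem:tail}
Let $B,C,D$ be disjoint finite unions of cones, where $D$ may be empty. Suppose that every direction in the closure of $C$ is interior to $BCD$. For every $w\ge0$ and $\eps>0$ there is an $m\ge w$ such that, for all $n>m$, there are finite sets
\[
B_n\subset\big(B\cup(C\cap Q_m)\big)\setminus Q_w,\qquad D_n\subset D\cup(C\setminus Q_n)
\]
with $\Delta(C_n;B_n,D_n)\le\eps$, where $C_n=(C\cap Q_n)\setminus Q_m$.
\end{lemma}

\begin{proof}
Delete the sites of $Q_w$ from $B$, $C$ and $D$, and put
\[
f(n)=\Delta\big(C\cap Q_n;\,B,\,D\cup(C\setminus Q_n)\big).
\]
Intersecting the last two sets with $Q_{2n}$ can only increase $f(n)$, and the deletion changes it by a bounded amount. So $f$ is bounded, by Corollary \ref{cor:polygon}. By \eqref{eq:chain},
\[
f(n)-f(m)=\Delta\big(C_n;\,B\cup(C\cap Q_m),\,D\cup(C\setminus Q_n)\big)\ge0 .
\]
Choose $m$ with $\sup f-f(m)<\eps$, and pass to finite subsets.
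\end{proof}

\section{Normality in all directions}

\begin{prop}\label{prop:sheaf}
If a state $\psi$ is normal on two cones that cover, then it is normal on every cone.
\end{prop}

\begin{proof}
Write $\Lambda[a,b]$ for the cone whose polar angles range over $[a,b]$. There is a $\theta\in(0,\pi)$ such that $\psi$ is normal on every cone of opening angle at most $\theta$. It suffices to show the following: if $\psi$ is normal on $\Lambda=\Lambda[a,b]$ with $b-a\ge\theta/2$, then it is normal on $\Lambda[a,b']$ whenever $b<b'<\min\{b+\theta/2,\,a+2\pi\}$.

Choose $b'<b_1<b_2$ below the same bound, and put
\[
B=\Lambda[b-\theta/4,\,b-\theta/8],\qquad C=\Lambda[b-\theta/8,\,b_1],\qquad D=\Lambda[b_1,b_2].
\]
The cone $BCD$ is convex, and $\psi$ is normal on it. Given $\eps$, choose $N$ such that $\psi$ is within $\eps$ of $\omega$ on $\Lambda\setminus Q_N$ and on $BCD\setminus Q_N$. Take $m$ from Lemma \ref{lem:tail} with $w=0$. For a long lattice vector $x$ in the interior of $B$,
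\[
BCD+x\subset BCD\setminus Q_N,\qquad (B\cup Q_m)+x\subset\Lambda\setminus Q_N .
\]
Let $A$ be the set $\Lambda\setminus Q_N$ with $(D\cup(C\setminus Q_m))+x$ removed. It contains $B_n+x$ and is disjoint from $C_nD_n+x$.

Apply Lemma \ref{lem:recover} to the translates of $B_n,C_n,D_n$. One channel then recovers both $\psi$ and $\omega$ on $A\cup(C_n+x)$ from their restrictions to $A$, up to $6\sqrt\eps$. Letting $n\to\infty$ gives
\[
\|\psi-\omega\|_{A\cup(C+x)}\le\eps+12\sqrt\eps .
\]
The set $A\cup(C+x)$ contains all but finitely many sites of $\Lambda[a,b']$. Since $\eps$ is arbitrary, Lemma \ref{lem:normal}(1) completes the proof.
\end{proof}

\begin{prop}\label{prop:nocharge}
If $\omega$ has no anyons, then every state $\psi$ that is normal on two cones that cover is normal.
\end{prop}

\begin{proof}
By Proposition \ref{prop:sheaf}, $\psi$ is normal on every cone. By Choquet's theorem, $\psi=\int\psi_\lambda\,d\mu(\lambda)$ with pure states $\psi_\lambda$.

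Fix a cone $\Lambda$ and a cone $\Lambda^+$ that is wider on both sides. Theorem \ref{thm:decouple}, with $P=\{0\}$, applies to
\[
X=(\Lambda\cap Q_{n'})\setminus Q_{2n},\qquad Y=\big((\Lambda^+\cap Q_{2n'})\setminus Q_n\big)^c .
\]
Let $\Pi$ be the test of Lemma \ref{lem:test} for this pair. Then
\[
\int\|\psi_\lambda-\omega\|_X\,d\mu\le6\,\psi(1-\Pi)^{1/2}\le6\big(Ke^{-cn}+\|\psi-\omega\|_{\Lambda^+\setminus Q_n}\big)^{1/2}.
\]
Let $n'\to\infty$ and then $n\to\infty$. By monotone convergence and Lemma \ref{lem:normal}(2), almost every $\psi_\lambda$ is normal on $\Lambda$. Countably many cones suffice, so almost every $\psi_\lambda$ is normal on all cones. Its GNS representation is then irreducible and satisfies the criterion, and hence $\psi_\lambda$ is normal. Dominated convergence gives $\|\psi-\omega\|_{Q_n^c}\to0$.
\end{proof}

\section{Joining two quadrants}

\begin{lemma}\label{lem:merge}
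Let $\varphi$ be a normal state, $Z\subset\ZZ^2$ and $\eps>0$. There is a channel $\calF$, supported in a finite subset of $Z$, with $\|\varphi\circ\calF-\omega\|_Z\le\eps$.
\end{lemma}

\begin{proof}
The states $\varphi\circ\calF$ form a convex set in the predual of $\calR(Z)$. By the Hahn--Banach theorem, it suffices to show that $\sup_\calF\varphi(\calF(x))=\|x\|$ for every positive $x\in\calR(Z)$.

Let $p\ne0$ be the spectral projection of $x$ above $\|x\|-\eta$. Since $\calR(Z)$ is a factor, it contains partial isometries with $\sum v_i^*v_i=1$ and $v_iv_i^*\le p$. A finite subfamily has $\sum\varphi(v_i^*xv_i)>\|x\|-2\eta$. Kaplansky's density theorem, applied to the column $(v_i)$, gives local $k_i\in\calA_Z$ with $\sum k_i^*k_i\le1$ that satisfy the same inequality. Together with $(1-\sum k_i^*k_i)^{1/2}$, they are the Kraus operators of a suitable channel.
\end{proof}

Fix one of the two diagonal lines through the origin. Let $G_\theta$ be the double cone of points that make an angle less than $\theta$ with this line. Thus $G_{\pi/4}$ is a pair of opposite quadrants. The complement of $G_\theta$ consists of two cones $U_\theta$ and $V_\theta$, which grow as $\theta$ decreases.

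\begin{defn}
A \emph{$(w,\eps)$-junction of radius $R\ge w$} is a channel $\mathcal J$ supported in $Q_R$ that resets $Q_w\cup(Q_R\setminus G_{\pi/4})$ and satisfies
\[
\|\omega\circ\mathcal J-\omega\|_{G_{\pi/16}\cup Q_w\cup Q_R^c}\le\eps .
\]
\end{defn}

Inside $Q_R$, a junction reads only the two quadrants without their tips. It fills in the tips, and its output has the correct correlations with everything outside $Q_R$. The radius can always be increased, by resetting the additional sites outside $G_{\pi/4}$.

\begin{thm}\label{thm:junction}
If $\omega$ has no anyons, then $(w,\eps)$-junctions exist for both diagonals, all $w$ and all $\eps>0$.
\end{thm}

\begin{proof}
We construct a $(w,K\sqrt\eps)$-junction for small $\eps$, with an absolute constant $K$. Apply Lemma \ref{lem:tail} with $C=V_{\pi/4}$, $B=V_{\pi/8}\setminus C$ and $D=\emptyset$. It gives a number $m$ and sets $B_n,C_n,D_n$. Let $\calE_n$ be the corresponding channels from Lemma \ref{lem:recover}. Put $Z=G_{\pi/4}\cup Q_m$.

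Starting from $\omega$, replace the state on $Q_m$ by a fixed state. Then apply a channel from Lemma \ref{lem:merge}, supported in $Z$. Call the composite channel $\calF$. We can arrange that the normal state $\varphi=\omega\circ\calF$ satisfies $\|\varphi-\omega\|_Z\le\eps$.

Let $\varphi'$ be a weak$^*$ limit point of the states $\varphi\circ\calE_n$. Each $\calE_n$ is supported in $V_{\pi/8}\setminus Q_w$. It maps $\calA_{ZC_n}$ into $\calA_Z$, and $ZC_n$ is disjoint from $D_n$. Since $Z\cup C$ contains $U_{\pi/4}^c\cup Q_w$, we get
\[
\|\varphi'-\varphi\|_{V_{\pi/8}^c\cup Q_w}=0,\qquad\|\varphi'-\omega\|_{U_{\pi/4}^c\cup Q_w}\le K\sqrt\eps .
\]
Let $z$ be the central projection of Lemma \ref{lem:normal} for $U_{\pi/4}^c$, and put $\psi=\varphi'(z\,\cdot\,)/\varphi'(z)$. Then $\|\psi-\varphi'\|\le K\sqrt\eps$. The state $\psi$ is normal on $U_{\pi/4}^c$. It is also normal on $V_{\pi/8}^c$, because it is dominated by a multiple of $\varphi'$. These two cones cover, so $\psi$ is normal by Proposition \ref{prop:nocharge}.

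Now apply Corollary \ref{cor:duality} twice. For $\psi$ and $\omega$ use the cones $U_{\pi/4}^c$ and $U_{\pi/16}$. For $\psi$ and $\varphi$ use $V_{\pi/8}^c$ and $V_{\pi/16}$. Since $U_{\pi/16}^c\cap V_{\pi/16}^c=G_{\pi/16}$, we obtain
\[
\|\varphi-\omega\|_{G_{\pi/16}\cup Q_w\cup Q_R^c}\le K\sqrt\eps
\]
for large $R$. We may assume that $Q_R$ contains the support of $\calF$. Resetting the sites of $Q_R\setminus Z$ in addition does not affect this estimate, and it turns $\calF$ into a junction.
\end{proof}

\chapter{Invertibility}

In this chapter we assemble the junctions into a circuit, correct its error, and prove the main theorem.

\begin{defn}
An \emph{$(\ell,\eps)$-preparation} of $\omega$ is a state $\Psi$ on $\calA\otimes\calB$, for some spin system $\calB$, that is obtained from a pure product state by a circuit of range $\ell$ and satisfies $\|\Psi|_\calA-\omega\|_Q\le\eps$ for every square $Q$ of side $9\ell$.
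\end{defn}

\section{Approximate preparation}

\begin{prop}\label{prop:prepare}
Suppose that for every $\eta>0$ there are arbitrarily large $w$ for which $(w,\eta)$-junctions exist for both diagonals. Then for every $\eps>0$ there are $(\ell,\eps)$-preparations with arbitrarily large $\ell$.
\end{prop}

\begin{proof}
Take the two junctions with a common radius $R$, and a checkerboard with squares of side $L>4R$. At each vertex $v$, orient $G_{\pi/4}+v$ along the two white squares. An \emph{island} is a white square with the boxes $Q_w+v$ at its corners removed. A \emph{hole} is obtained from a black square in two steps. At each corner $v$, add the part in $Q_R+v$ of that cone, $U_{\pi/16}+v$ or $V_{\pi/16}+v$, which contains the square. Then remove the boxes $Q_w+v$.

Let $X$ be a hole and $P$ the set of corners of its square. Let $Y$ consist of the other holes and of the sites farther than $L$ from the square. Near a corner, $X$ and $Y$ lie in opposite cones of opening angle $7\pi/8$, and elsewhere they are a fixed fraction of $L$ apart. Hence
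\[
|x-y|\ge\delta\,d(x,P)\ge\delta w\qquad(x\in X,\ y\in Y)
\]
with an absolute constant $\delta$. By Theorem \ref{thm:decouple} and Lemma \ref{lem:test}(1), there is a channel that resets $X$, avoids the other holes, has diameter $O(L)$, and changes $\omega$ by at most $Ke^{-cw}$. In the same way, an island is within $Ke^{-cw}$ of being independent of any finite union of other islands. These constants do not depend on $R$ or $L$.

Now act on a pure product state in three stages.
\begin{enumerate}
\item Prepare the restriction of $\omega$ on each island, independently.
\item Apply the junction at each vertex.
\item Apply the channels for the holes, in a bounded number of layers.
\end{enumerate}
By translation invariance, all choices can be made periodic. Dilating each channel to a unitary therefore needs auxiliary spins of bounded dimension. We obtain a circuit of range $\ell=K_0L$, with $K_0$ absolute.

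Let $a\in\calA$ have norm one and support in a square of side $9\ell$. Follow it backwards through the three stages. The number of channels that act on it is bounded by an absolute constant. Each channel of the third stage changes its expectation in $\omega$ by at most $Ke^{-cw}$. Afterwards the observable is supported outside all holes, and hence in $(G_{\pi/16}\cup Q_w\cup Q_R^c)+v$ for every $v$. The boxes $Q_R+v$ are disjoint, so each junction changes the expectation by at most $\eta$. The observable is then supported in boundedly many islands. There the state of the first stage is within $Ke^{-cw}$ of $\omega$.

The total error is at most $K(\eta+e^{-cw})$. Choose $\eta$ and $w$ first, then $R$, and then $L$.
\end{proof}

\section{From approximate to exact preparation}

The following iteration squares the error at each step, as do the flows used in perturbation theory \cite{BHM}. Its constants depend neither on the range of the circuit nor on the dimension of the auxiliary spins.

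\begin{thm}\label{thm:threshold}
There are absolute constants $\eps_*,\theta>0$ and a length $\ell_*$, depending on $\omega$, with the following property. If $\omega$ has an $(\ell,\eps_*)$-preparation with $\ell\ge\ell_*$, then $\omega$ is invertible. The interaction that generates $\alpha$ can be taken to have a finite $F$-norm for $F(r)=e^{-r^\theta}(1+r)^{-3}$.
\end{thm}

\begin{proof}
For a square $Q$ of side $3r$, let $\Pi_Q$ be the test of Lemma \ref{lem:test} supported in the concentric square of side $9r$. Theorem \ref{thm:decouple} gives $\omega(1-\Pi_Q)\le Ke^{-cr}$. Put
\[
\ell_k=M^k\ell,\qquad\eps_k=K_1^{-1}\,2^{-2^k},
\]
where the absolute constants $M\ge2$ and $K_1$ are determined below. Then $\eps_{k+1}=K_1\eps_k^2$. For large $\ell_*$, every term of the form $Ke^{-c\ell_k}$ in this proof is at most $\eps_k^4$, for all $k$.

We construct circuits $W_k$ of range $\ell_k$ such that the states $\Psi_k=\phi(W_k^*\,\cdot\,W_k)$ satisfy
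\begin{equation}\label{eq:induct}
\Psi_k(1-\Pi_Q)\le\eps_k^2\qquad\text{for all squares }Q\text{ of side }3\ell_k .
\end{equation}
The system $\calB$ and the product state $\phi$ stay fixed. For $k=0$, the given circuit has this property if $\eps_*=\eps_0^2/2$. Assume \eqref{eq:induct} for some $k$, and write $W=W_k$ and $\eps=\eps_k$.

\emph{The target is nearly a product state.} Let $\nu_k=\Psi_k|_\calB$, and define
\[
\sigma=(\omega\otimes\nu_k)(W\,\cdot\,W^*).
\]
Group the sites into blocks of side $\ell_k$, indexed by $x\in\ZZ^2$. For a finite set $S$ of blocks, let $\ket{0_S}$ be the vector of $\phi$ and $\sigma_S$ the density matrix of $\sigma$. Put $n_x=1-\ket{0_x}\bra{0_x}$ and $n_S=\prod_{x\in S}n_x$.

The projection $Wn_xW^*$ is supported in a square of side $3\ell_k$ and has expectation zero in $\Psi_k$. Apply Lemma \ref{lem:test}(2), with $E$ the auxiliary spins of this square. It gives
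\begin{equation}\label{eq:one}
\sigma(n_x)\le9\eps^2 .
\end{equation}
If $|x-y|\ge7$, the two squares are more than $2\ell_k$ apart, so $\nu_k$ is a product on them. Take the partial expectation in $\nu_k$ and use \eqref{eq:cluster} for $\omega$. This gives
\begin{equation}\label{eq:two}
\sigma(n_xn_y)\le\sigma(n_x)\sigma(n_y)+Ke^{-c\ell_k}\le82\eps^4 .
\end{equation}

\emph{The correction.} Call a non-empty set $S$ of blocks \emph{small} if its diameter is at most $6$. For small $S$ put
\[
\chi_S=n_S\sigma_S\ket{0_S},\qquad u_S=\exp\big(\ket{\chi_S}\bra{0_S}-\ket{0_S}\bra{\chi_S}\big).
\]
By \eqref{eq:one}, $\|\chi_S\|\le3\eps$. Under translations by $7\ZZ^2$, the small sets fall into a fixed number $N$ of orbits, and each orbit consists of disjoint sets. Let $U_k$ be the circuit with the gates $u_S$, one layer for each orbit. Put $W_{k+1}=WU_k$ and $M=1+7N$.

Let $X$ be a finite set of blocks, and let $U_X$ be the part of $U_k$ made of the gates with $S\subset X$. We claim that
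\begin{equation}\label{eq:newton}
U_X\ket{0_X}=\sigma_X\ket{0_X}+O(\eps^2),
\end{equation}
with a constant that depends only on $|X|$. Expanding the gates gives
\[
U_X\ket{0_X}=\ket{0_X}+\sum_{S\subset X\text{ small}}\chi_S\otimes\ket{0_{X\setminus S}}+O(\eps^2).
\]
On the other hand, decompose $\sigma_X\ket{0_X}$ with the projections $n_S\otimes\ket{0_{X\setminus S}}\bra{0_{X\setminus S}}$, for $S\subset X$.
\begin{itemize}
\item For $S=\emptyset$, the component is $(1-O(\eps^2))\ket{0_X}$, by \eqref{eq:one}.
\item If $S$ contains $x,y$ with $|x-y|\ge7$, the component has norm at most $\sigma(n_xn_y)^{1/2}=O(\eps^2)$, by \eqref{eq:two}.
\item For small $S$, the component is $n_S\sigma_S'\ket{0_S}\otimes\ket{0_{X\setminus S}}$, where $\sigma_S'=\bra{0_{X\setminus S}}\sigma_X\ket{0_{X\setminus S}}$. The operator $\sigma_S-\sigma_S'$ is positive and has trace at most $9|X|\eps^2$.
\end{itemize}
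This proves \eqref{eq:newton}.

\emph{The new error.} Let $Q$ have side $3\ell_{k+1}$, and put $T=W^*(1-\Pi_Q)^{1/2}W$. There is a set $X$ of blocks, with $|X|$ bounded by an absolute constant, that contains the support of $T$ and satisfies $U_k^*T^2U_k=U_X^*T^2U_X$. By \eqref{eq:newton},
\[
\Psi_{k+1}(1-\Pi_Q)^{1/2}=\|TU_X\ket{0_X}\|\le\|T\sigma_X\ket{0_X}\|+O(\eps^2)\le\sigma(T^2)^{1/2}+O(\eps^2).
\]
But $\sigma(T^2)=\omega(1-\Pi_Q)\le\eps^4$. So the right side is at most $K_1\eps^2$ with an absolute constant $K_1$. This proves \eqref{eq:induct} for $k+1$.

\emph{The limit.} Define a time-dependent interaction by running the circuit $W_0$ during $[1/2,1]$, and the circuit $U_k$ during $[2^{-k-2},2^{-k-1}]$. Run one layer at a time, switching it on and off continuously. While $U_k$ runs, each site belongs to at most one non-zero term. That term has norm at most $K2^k\eps_k$ and diameter at most $7M^k\ell$. If $M^\theta<2$, the interaction therefore has a finite $F$-norm for the stated $F$. Let $\alpha$ be the automorphism that it generates. For local $a$, the element $W_k^*aW_k$ is supported on $O(\ell_k^2)$ sites, so
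\[
\|\alpha(a)-W_k^*aW_k\|=O\Big(\ell_k^2\sum_{j\ge k}\eps_j\Big)\longrightarrow0 .
\]
Thus $\Psi_k\to\phi\circ\alpha$ in the weak$^*$ topology. By \eqref{eq:induct} and Lemma \ref{lem:test}(2), the restriction of $\phi\circ\alpha$ to $\calA$ is $\omega$. A state with a pure marginal is a product, so $\phi\circ\alpha=\omega\otimes\nu$. The state $\nu$ is pure because $\phi\circ\alpha$ is.
\end{proof}

\section{Anyons and invertibility}

\begin{thm}\label{thm:main}
Let $\omega$ satisfy Assumption \ref{ass:main}. Then $\omega$ is invertible if and only if it has no anyons. In that case $\omega\otimes\nu=\phi\circ\alpha$, where $\alpha$ is generated by an interaction with a finite $F$-norm for $F(r)=e^{-r^\theta}(1+r)^{-3}$, and $\theta>0$ is an absolute constant.
\end{thm}

\begin{proof}
If $\omega$ has no anyons, apply Theorem \ref{thm:junction}, Proposition \ref{prop:prepare} and Theorem \ref{thm:threshold} in turn.

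The converse is due to \cite{NO,BGNW}. We include a proof for our definitions. Let $\omega\otimes\nu=\phi\circ\alpha$, and let $\psi$ be a vector state of an irreducible representation that satisfies the criterion. Then $\psi$ is normal on every cone. Put $\chi=(\psi\otimes\nu)\circ\alpha^{-1}$, and for finite $X$ let $p_X$ be the support projection of $\phi$ on $X$.

Let $\Lambda$ be a quadrant, $\Lambda^+$ a cone that is wider on both sides, and $X\subset\Lambda\setminus Q_{2n}$. By \eqref{eq:localize}, $\alpha^{-1}(p_X)$ is within $o(1)$ of an element supported in $\Lambda^+\setminus Q_n$, uniformly in $X$ as $n\to\infty$. On that set $\psi\otimes\nu$ is within $o(1)$ of $\omega\otimes\nu$, by Lemma \ref{lem:normal}(2). Hence $\chi(p_X)\to1$ uniformly. The projections for the four quadrants commute, so the same holds for all finite $X\subset Q_{2n}^c$. It follows that $\|\chi-\phi\|_{Q_{2n}^c}\to0$, and so $\chi$ is normal in the GNS representation of $\phi$. Then $\psi\otimes\nu$ is normal in that of $\omega\otimes\nu$. Thus $\psi$ is normal, and its representation is equivalent to $\pi_0$.
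\end{proof}

We end with a sufficient condition in terms of entropy. Put
\[
\Gamma(w)=\lim_{R\to\infty}\Delta\big(Q_w;\ (G_{\pi/4}\cap Q_R)\setminus Q_w,\ Q_R\setminus(G_{\pi/4}\cup Q_w)\big).
\]
Suppose that the entropy has the familiar form of a boundary term, minus a topological entanglement entropy for each boundary component, plus a vanishing error. Then $\Gamma(w)$ tends to twice the topological entanglement entropy \cite{LvL}.

\begin{cor}
If $\omega$ satisfies Assumption \ref{ass:main} and $\liminf_{w\to\infty}\Gamma(w)=0$, then $\omega$ is invertible.
\end{cor}

\begin{proof}
Let $B$ and $D$ be the last two sets in the definition of $\Gamma(w)$. The channel of Lemma \ref{lem:recover}, combined with a reset of $D$, is a junction. Exchanging $B$ and $D$ gives a junction for the other diagonal. Now apply Proposition \ref{prop:prepare} and Theorem \ref{thm:threshold}.
\end{proof}

\backmatter
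\end{document}
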